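\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\def\co{\colon\thinspace}
\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\K{\mathbb{K}}
\def\T{\mathbb{T}}
\def\G{\mathcal{G}}
\def\D{\mathcal{D}}
\def\HH{\mathcal{H}^*}
\def\tH{\widetilde{Ham}(M,\omega)}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\title[Independent Calabi quasimorphisms]{Truncated Floer theory, weak approximation, and independent Calabi quasimorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Usher showed that a closed symplectic manifold with generically field-split big quantum homology admits a Calabi quasimorphism and a symplectic quasi-state. We prove that, in dimension at least four, the same hypothesis yields infinitely many linearly independent stable Calabi quasimorphisms, one for each large prime. In dimension at least six the associated quasi-states are linearly independent as well. No monotonicity or genericity of the symplectic form is required, so the results apply to all toric manifolds and all point blowups of these dimensions. We reduce deformed Floer theory modulo a prime below a fixed energy, and separate the primes by means of an explicit Lagrangian torus in $T^*T^2$.
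\end{abstract}
\maketitle

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$. Entov and Polterovich \cite{EP03},\cite{EP06} discovered that a field summand in the quantum homology of $M$ turns Floer-theoretic spectral invariants into a Calabi quasimorphism on $\tH$ and a symplectic quasi-state on $C(M)$. Usher \cite[Theorems 1.4 and 1.5]{U11} (see also \cite{FOOO19}) showed that it is enough to have a field summand in the even homology for one of the deformed quantum products $\ast_\eta$. In this case $M$ is said to have \emph{generically field-split big quantum homology}. The condition holds for all toric manifolds and for all point blowups \cite[Theorem 1.6]{U11}.

This is an existence theorem. Although uncountably many $\eta$ are available, \cite{U11} leaves open whether they give more than one quasimorphism. We will show that the hypothesis always produces infinitely many once $n\geq 2$. They are obtained by fixing $\eta$ and varying the characteristic of the coefficients.

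\subsection{Calabi quasimorphisms and quasi-states}

\begin{theorem}\label{main}
Suppose that $(M,\omega)$ has generically field-split big quantum homology. Then to each sufficiently large prime $p$ one can associate a stable Calabi quasimorphism $\mu_p\co\tH\to\R$, with defect bounded independently of $p$, and a symplectic quasi-state $\zeta_p\co C(M)\to\R$, so that the following hold.
\begin{itemize}
\item[(i)] If $\dim M\geq4$, then for any distinct $p_1,\ldots,p_r$ the image of $(\mu_{p_1},\ldots,\mu_{p_r})$ is dense in $\R^r$. In particular the $\mu_p$ are linearly independent.
\item[(ii)] If $\dim M\geq 6$, the $\zeta_p$ are linearly independent.
\end{itemize}
\end{theorem}

The construction is completed in Corollary \ref{qm}, and parts (i) and (ii) are proven in Sections \ref{qmsect} and \ref{qssect}. Combining this with \cite[Theorem 1.6]{U11} gives:

\begin{cor}
Let $(M,\omega)$ be a closed symplectic toric manifold, or a point blowup of any closed symplectic manifold. If $\dim M\geq4$, the stable Calabi quasimorphisms on $\tH$ span an infinite-dimensional space. If $\dim M\geq6$, so do the symplectic quasi-states.
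\end{cor}

Infinite independent families were known on particular manifolds. Fukaya--Oh--Ohta--Ono \cite{FOOO19} obtained them by varying $\eta$ on the monotone $S^2\times S^2$ and on certain blowups of $\C P^2$, and Borman \cite{Bo} produced a toric example in each dimension at least four. The idea of varying the coefficients is due to Kawamoto--Shelukhin \cite{KaS}, who distinguished the quasimorphisms of $\C P^n$ over $\C$ and over $\F_2$. Sun \cite{Su} recently used the $2$-adic valuation to interpolate between these two, obtaining a continuum on $\C P^n$ for $n\geq2$. All of these results start from known disjoint rigid subsets of the manifold. Our argument takes place in Darboux charts and needs no such information.

Some restriction on the dimension is needed in (ii), since on $S^2$ the only symplectic quasi-state is the median one \cite{EP06}. We do not know whether (ii) holds in dimension four. We also do not decide which combinations of the $\mu_p$ descend to $Ham(M,\omega)$.

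\subsection{Weak approximation}

Each $\mu_p$ is Lipschitz with respect to a conjugation-invariant spectral pseudonorm $\nu_p$. Part (i) of Theorem \ref{main} follows from the fact that these pseudonorms are as independent as the absolute values on a number field.

\begin{theorem}\label{weak}
In the situation of Theorem \ref{main}, let $\dim M\geq4$. Given distinct large primes $p_1,\ldots,p_r$, elements $g_1,\ldots,g_r\in\tH$, and $\ep>0$, there is $g\in\tH$ with $\nu_{p_i}(g_i^{-1}g)<\ep$ for all $i$.
\end{theorem}

The source of this independence is the following example, in which $c_-\leq c_+$ are Viterbo's extreme minimax values (Section \ref{gfsect}).

\begin{theorem}\label{torus}
For every prime $p$ there is a Lagrangian torus $L\subset T^*T^2$, Hamiltonian isotopic to the zero section, with a generating function $S$ such that
\[ c_+^{\K}(S)<c_-^{\F_p}(S)\]
for every field $\K$ of characteristic different from $p$.
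\end{theorem}

\subsection{Summary of the paper, with remarks about the foundations}

Section \ref{floersect} constructs spectral invariants in characteristic $p$. The counts in \cite{U11} are rational numbers and cannot be reduced modulo $p$. However, below a fixed energy only finitely many primes occur in their denominators, and we show that a field summand makes it possible to recover spectral invariants from this truncated theory. Our use of products here is inspired by Kislev--Shelukhin \cite{KiS}. We do not use the integral Floer theory of Bai--Xu \cite{BX}, because our hypothesis concerns the usual rational Gromov--Witten invariants.

As in \cite{U11}, the virtual counts are defined by Kuranishi structures and multisections \cite{FO},\cite{FOOO09}. If $M$ is strongly semipositive, in particular if $\dim M=4$, the classical construction in \cite{U11} can be used instead.

Section \ref{topsect} proves Theorem \ref{torus} and feeds it into Viterbo's symplectic homogenization \cite{V23}. Section \ref{qmsect} deduces Theorem \ref{weak}. Quasi-states only see autonomous Hamiltonians, so they require a further argument. This is given in Section \ref{qssect}, where weak approximation is applied on the transversals of flow boxes; the passage to a transversal accounts for the two extra dimensions in Theorem \ref{main}(ii).

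\subsection{Some conventions}
\begin{itemize}
\item[(a)] Signs are as in \cite{U11}: $\iota_{X_H}\omega=-dH$, and the action is $\mathcal{A}_H=-\int v^*\omega+\int H\,dt$. We put $\|H\|=\int_0^1\max_M|H(t,\cdot)|\,dt$. The displacement energy of $U\subset M$ is $\mathcal{E}(U)$.
\item[(b)] Let $\G=\tH\times\R$. A Hamiltonian $H$ determines $[H]\in\G$, whose second component is the mean of $H$. We write $\bar H(t,\cdot)=-H(-t,\cdot)$, and $HK$ for the concatenation with $[HK]=[H][K]$. Hamiltonians that are concatenated are taken to vanish near $t=0$.
\item[(c)] ``Nondegenerate'' includes the requirement \cite[Definition 3.3]{U11} that the orbits miss the fixed cycles of codimension at least four which are used to define the deformation. By general position this requirement can be maintained in one-parameter families. We write $\HH$ for the set consisting of $0$ and the nondegenerate Hamiltonians.
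\item[(d)] A \emph{Calabi quasimorphism} is a homogeneous quasimorphism $\mu$ on $\tH$ with $\mu(\tilde\phi_H)=\int_0^1\int_MH\omega^n\,dt$ whenever $H$ is supported in a displaceable open set. It is \emph{stable} if
\[\mu(\tilde\phi_K)-\mu(\tilde\phi_H)\leq vol(M)\int_0^1\max_M(H-K)\,dt\]
for all $H,K$ of mean zero. Symplectic quasi-states are as in \cite{EP06}, including the vanishing and invariance properties.
\item[(e)] $\Lambda$ is the Novikov field of series $\sum a_iT^{g_i}$ with $a_i\in\C$ and real $g_i\to\infty$; it is algebraically closed. Its valuation ring is $\Lambda_0$, and $\Gamma_\omega=\omega(\pi_2(M))$. Complexes are $\Z/2$-graded, and their elements are assumed to have pure parity.
\end{itemize}

\section{Hamiltonian Floer theory and its truncations}\label{floersect}

From now on $M$ has generically field-split big quantum homology.

\subsection{The deformation parameter}

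The classical intersection ring has no field summand, so $\Gamma_\omega\neq0$. Fix a positive $\delta\in\Gamma_\omega$, and a basis $\Delta_i$ for $\oplus_{j<n}H_{2j}(M;\mathbb{Q})$ represented by embedded submanifolds.

\begin{lemma}
There are integers $z_i$ such that, for $\eta=T^\delta\sum z_i\Delta_i$, the even homology with the product $\ast_\eta$ has a field summand.
\end{lemma}
\begin{proof}
The proof of \cite[Theorem 7.8]{U11} provides a series
\[ g(z)=\sum_\beta g_\beta(z')e^{z''\cdot\beta}T^{\omega(\beta)}\neq0\]
such that there is a field summand at $\sum z_i\Delta_i$ whenever the $z_i$ have nonnegative valuation and $g(z)\neq0$. Here $z''$ is the codimension-two part of $z$, the remaining part is $z'$, and the $g_\beta$ are polynomials. The part of $g(T^\delta z)$ of degree $d$ in $z$ is $T^{d\delta}$ times that of $g(z)$. Hence the coefficients of the powers of $T$ in $g(T^\delta z)$ are polynomials in $z$, not all zero. Choose an integer point at which one of them does not vanish.
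\end{proof}

Fix such an $\eta$. Over $\Lambda$ there is then an idempotent $e$ with $e\ast_\eta H_{ev}(M;\Lambda)=\Lambda e$. It annihilates the odd homology: otherwise Poincar\'e duality would give odd classes whose product is a nonzero multiple of $e$, whereas such a product has square zero. Choose $b\geq0$ with $\hat e=T^be\in H_*(M;\Lambda_0)$. Then
\begin{equation}\label{char}
\hat e\ast_\eta x=\lambda(x)\hat e
\end{equation}
for an even unital ring homomorphism $\lambda$, and multiplication by $\hat e$ has supertrace $T^b$. Applying (\ref{char}) to the powers of $x$ shows that $\lambda$ maps $H_*(M;\Lambda_0)$ to $\Lambda_0$.

Put $E=5b+20$. Let $\Gamma\subset\R$ be a countable group containing $\Gamma_\omega$, $E$, and all exponents occurring in $\hat e$ and in the values of $\lambda$ on $H_*(M;\mathbb{Q})$.

\subsection{Operations below a fixed energy}

In forming products we treat words in Hamiltonians as elements of a free group, with $0$ as the identity and $\bar H$ as the inverse of $H$. Formulas are asserted only when the Hamiltonians indexing the complexes lie in $\HH$. Let $\tr$ denote the coefficient of the point class.

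\begin{prop}\label{package}
There is an integer $N$ with the following property. Over
\[A=\Z[1/N][T^{\R_{\geq0}}]/(T^{5E})\]
there are finite free complexes $C(H)$, with $C(0)=H_*(M;A)$ having zero differential, together with products $C(H)\otimes C(K)\to C(HK)$ and chain maps $\Phi^a_{H,K}\co C(H)\to C(K)$ for $a\geq\int_0^1\max(K-H)\,dt$. Up to chain homotopy they satisfy:
\begin{itemize}
\item[(i)] The products are associative and reduce to $\ast_\eta$ on $C(0)$. We have $xy=\pm yx$ if $x\in C(0)$, or if $x\in C(H)$ and $y\in C(\bar H)$.
\item[(ii)] $C(\bar H)$ is the dual complex of $C(H)$, by the pairing $\tr(xy)$.
\item[(iii)] $\Phi^0_{H,H}=id$, $\Phi^{a'}_{K,L}\Phi^a_{H,K}=\Phi^{a+a'}_{H,L}$, and $\Phi^{a+a'}_{H,K}=T^{a'}\Phi^a_{H,K}$ for $a'\geq0$.
\item[(iv)] $\Phi^a_{H,K}$ is $C(0)$-linear, and $\Phi^a_{H,K}(x)y=x\Phi^a_{\bar K,\bar H}(y)$. For concatenations without cancellation,
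\[\Phi^a_{H,H'}(x)\,\Phi^{a'}_{K,K'}(x')=\Phi^{a+a'}_{HK,H'K'}(xx').\]
\end{itemize}
Moreover, for $H\neq0$ the contractible one-periodic orbits $\alpha$ form a basis of $C(H)$. If $T^s\alpha$ is given degree $s+\mathcal{A}_H(\alpha)\in\R/\Gamma$, and $H_*(M;\Z)$ degree zero, then differentials and products preserve the degree and $\Phi^a_{H,K}$ raises it by $a$.
\end{prop}

\begin{proof}
With complex coefficients these are the standard filtered operations of the $\eta$-deformed theory \cite[Section 3]{U11},\cite{FOOO19}; see \cite{Sc},\cite{KiS} for the undeformed case. We recall their form. Each counts maps from a punctured sphere with a Hamiltonian connection, subject to the incidence conditions given by $\eta$. Morse trajectories are attached at the punctures labelled by $0$. Products use flat connections, obtained by mapping the surface to a wedge of circles with one circle for each letter. The map $\Phi^a_{H,K}$ uses a monotone interpolation between $H$ and $K$.

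A solution is weighted by its $\eta$-dependent factor and by $T^{a+\mathcal{A}_{in}-\mathcal{A}_{out}}$, where $a=0$ for differentials and products. This gives the statement about degrees. The exponent is at least the energy of the solution, bubbles included. The identities follow by gluing and by deforming the surface and the connection within the same curvature bound.

What has to be shown is that the denominators are controlled independently of the Hamiltonians. First invert the orders of the torsion in $H_*(M;\Z)$, so that the Morse complex is homotopy equivalent to its homology. Identities whose inputs and outputs all lie in $C(0)$ then follow from their complex versions.

Next consider the $\eta$-dependent factors. A term with $j$ incidence conditions is a multiple of $T^{j\delta}/j!$. After choosing a capping disc for each orbit and rescaling the generators, the codimension-two part of $\eta$ contributes factors $\exp(mT^\delta)$ with $m\in\Z$. So these factors involve only primes at most $5E/\delta$.

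Finally consider the virtual counts. Take all almost complex structures in a small neighborhood of a fixed $J_0$, so that nonconstant spheres have area at least some $\hbar_0>0$. Let $\ell>5E/\hbar_0$ be prime. A stable solution of energy less than $5E$ has no automorphism of order $\ell$. Indeed, automorphisms fix the principal components pointwise. There are fewer than $\ell$ nonconstant sphere components, and each has covering multiplicity less than $\ell$, so an automorphism of order $\ell$ would fix each of these pointwise too. By stability it would then also fix the constant components.

Thus, for suitable $N$, all isotropy groups in the relevant Kuranishi structures have order dividing a power of $N$. The same holds for the parametrized spaces defining the homotopies. The inductive construction of compatible transverse multisections in \cite{FO},\cite[Appendix A1]{FOOO09} starts from single-valued local sections and uses the following operations:
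\begin{itemize}
\item symmetrization under an isotropy group, which multiplies the number of branches by the order of that group;
\item sums and fiber products, under which the numbers of branches multiply;
\item cutting off, and extending from a boundary or from a smaller chart, which locally preserve the number of branches.
\end{itemize}
So the number of branches can be taken everywhere locally to divide a power of $N$. The multiplicity of a zero is an integer divided by the number of branches and by the order of the isotropy group. It therefore lies in $\Z[1/N]$.
\end{proof}

Let $O\subset\C$ be the ring generated by $1/N$ and by the finitely many coefficients below $T^{5E}$ of $\hat e$ and $\lambda$. Since $O$ is finitely generated, for all sufficiently large primes $p$ it admits a homomorphism to a finite field $\K$ of characteristic $p$. Fix one for each such $p$, and use it to reduce $\hat e$, $\lambda$, and all of the above operations to $\K$. The identity (\ref{char}) and the value of the supertrace persist.

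\subsection{Spectral invariants}

Fix $p$, and let $V(H)$ be the homology of $C(H)$ over $\K[T^{\R_{\geq0}}]/(T^E)$. For $x\in V(H)$ and $y\in V(\bar H)$ let $v(x,y)\in[0,E)\cup\{\infty\}$ be the valuation of $\lambda(xy)$. Put
\[\gamma(H)=\min_{x,y}v(x,y),\qquad w(x)=\min_yv(x,y)-\gamma(H)\geq0.\]
The next proof shows that $V(H)$ is finitely generated, so these minima are attained.

\begin{lemma}\label{bound}
We have $\gamma(H)\leq b$ for all $H\in\HH$.
\end{lemma}
\begin{proof}
Let $f_H$ be multiplication by $\hat e$ on $C(H)$. Suppose $\|H-K\|<1$, and put $\Phi=\Phi^1_{H,K}$ and $\Phi'=\Phi^1_{K,H}$. The supertrace is cyclic and is invariant under chain homotopy, so
\[T^2\,\mathrm{str}f_H=\mathrm{str}(f_H\Phi'\Phi)=\mathrm{str}(\Phi f_H\Phi')=T^2\,\mathrm{str}f_K.\]
Hence the two supertraces agree modulo $T^{4E}$. Joining $H$ to $0$ by such steps gives $\mathrm{str}f_H\equiv T^b$ modulo $T^{4E}$.

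Lift the two components $d_0,d_1$ of the differential to the Novikov valuation ring over $\K$, and choose bases in which $d_0$ is diagonal. Replace by zero the diagonal entries divisible by $T^{2E}$. Since $d_0d_1$ and $d_1d_0$ vanish modulo $T^{4E}$, the rows and columns of $d_1$ indexed by the remaining entries are divisible by $T^{2E}$; replace them by zero as well. We get an actual differential $d'$, congruent to the original one modulo $T^{2E}$. By the Smith normal form there is a basis $u_i,u_i',u_j''$ with $d'u_i=T^{\beta_i}u_i'$ and $d'u_i'=d'u_j''=0$.

The map $f_H$ commutes with $d'$ modulo $T^{2E}$. So if $\beta_i\leq E$, its diagonal entries at $u_i$ and $u_i'$ agree modulo $T^E$, and they cancel in the supertrace. Some other basis vector $x$ must therefore have a diagonal entry of valuation at most $b$. Modulo $T^E$ this $x$ is a cycle and its dual covector $y$ is a cocycle. The diagonal entry is $\tr(\hat exy)=\lambda(xy)\tr(\hat e)$, so $v(x,y)\leq b$.
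\end{proof}

Choose $x_H,y_H$, homogeneous for the $\R/\Gamma$-grading, with $v(x_H,y_H)=\gamma(H)$. For $H=0$ take both to be $[M]$. By Proposition \ref{package}(i),
\[\lambda(xy)\lambda(x_Hy_H)=\pm\lambda(xy_H)\lambda(x_Hy).\]
Taking valuations shows that, below $E-b$, the minimum defining $w(x)$ is attained at $y_H$, and symmetrically for $w(y)$. It follows that
\begin{equation}\label{rankone}
v(x,y)=w(x)+w(y)+\gamma(H)\quad\text{if either side is less than }E-b.
\end{equation}

Suppose that $\Phi\co V(H)\to V(K)$ has an \emph{adjoint} $\Phi^*\co V(\bar K)\to V(\bar H)$, meaning that $v(\Phi x,y)=v(x,\Phi^*y)$. Put $\ord\Phi=w(\Phi x_H)$. Applying (\ref{rankone}) to $v(\Phi x,y_K)=v(x,\Phi^*y_K)$, for the given $x$ and for $x_H$, yields
\begin{equation}\label{ord}
w(\Phi x)=w(x)+\ord\Phi\quad\text{if either side is less than }E-2b.
\end{equation}
By Proposition \ref{package}(i),(iv), this applies to the maps $\Phi^a_{H,K}$ and to multiplication on either side by a fixed element.

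For $\|H-K\|<1$ and $\int\max(K-H)\leq a\leq2$, equation (\ref{ord}) gives $\ord\Phi^a_{H,K}+\ord\Phi^2_{K,H}=a+2$. So all of these orders are at most $4$. Define
\[\Delta(H,K)=a-\ord\Phi^a_{H,K}.\]
By Proposition \ref{package}(iii), this does not depend on $a$, and $\Delta(H,K)+\Delta(K,L)=\Delta(H,L)$ for every triangle with sides of norm less than $1$. Since $\HH$ is dense in a normed vector space, every closed chain of such steps can be filled by such triangles. Hence there is a unique function $c=c_p$ on $\HH$ with
\[c(0)=0,\qquad c(K)-c(H)=\Delta(H,K)\quad\text{when }\|H-K\|<1.\]

\begin{prop}\label{props}
The function $c$ extends continuously to all Hamiltonians and satisfies:
\begin{itemize}
\item[(i)] $c(K)-c(H)\leq\int_0^1\max(K-H)\,dt$.
\item[(ii)] $c(HK)\leq c(H)+c(K)$, and $c(H)+c(\bar H)\leq b$.
\item[(iii)] If $H$ is nondegenerate, then $c(H)\in Spec(H)+\Gamma$, where $Spec(H)$ is the action spectrum.
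\item[(iv)] $c(H)$ depends only on $[H]$, and is invariant under conjugation by $Symp_0(M,\omega)$.
\item[(v)] If $H$ is supported in $U$, then $c(H)\leq\mathcal{E}(U)$.
\end{itemize}
\end{prop}

\begin{proof}
Since orders are nonnegative, $\Delta(H,K)\leq\int\max(K-H)$. Subdividing the segment from $H$ to $K$ gives (i), and with it the continuous extension.

For (ii), let $H,K$ be generic and put $m(H,K)=w(x_Hx_K)$. We have $v(x_Hx_K,y_Ky_H)=\gamma(H)+\gamma(K)$, so $0\leq m(H,K)\leq2b$ by (\ref{rankone}). By (\ref{ord}),
\[w(xx')=w(x)+w(x')+m(H,K)\]
if either side is less than $E-2b$. Let $H',K'$ be within distance $1/2$ of $H,K$. Apply $w$ to the last identity of Proposition \ref{package}(iv), with $x=x_H$, $x'=x_K$ and $a=a'=1/2$. The result is
\[m(H',K')-m(H,K)=\Delta(H,H')+\Delta(K,K')-\Delta(HK,H'K').\]
Starting from $m(0,0)=0$ we conclude that $c(H)+c(K)-c(HK)=m(H,K)\geq0$.

Similarly, for $\|H-K\|<1$ we have $\Phi^1_{H,K}(x_H)\Phi^1_{\bar H,\bar K}(y_H)=T^2x_Hy_H$. By (\ref{rankone}) this says that $\gamma(K)-\gamma(H)=\Delta(H,K)+\Delta(\bar H,\bar K)$. Hence $c(H)+c(\bar H)=\gamma(H)\leq b$.

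For (iii), note that $v(x,y)\equiv\deg x+\deg y$ modulo $\Gamma$ for homogeneous elements with $v(x,y)<\infty$. Therefore $\Delta(H,K)\equiv\deg x_K-\deg x_H$, and so $c(H)\equiv\deg x_H$. Suppose this degree is not in $Spec(H)+\Gamma$. Then neither $0$ nor $E$ occurs as an exponent in any chain of this degree. Dividing a homogeneous representative of $x_H$ by a small positive power of $T$ thus gives another cycle modulo $T^E$. This contradicts the minimality of $v(x_H,y_H)$.

The last two parts follow in the usual way \cite{Sc},\cite{EP03}. By (i) and (iii), $c$ is constant along any path of nondegenerate Hamiltonians with constant spectrum, because $Spec(H)+\Gamma$ is countable. Applied to homotopies with fixed class in $\G$ and to conjugation by symplectic isotopies, this gives (iv). If $K$ is nondegenerate and displaces $U$, the spectrum of $K(sH)$ is independent of $s$. So
\[c(H)\leq c(KH)+c(\bar K)=c(K)+c(\bar K)\leq\int_0^1(\max K-\min K)\,dt,\]
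which gives (v).
\end{proof}

For $g\in\G$ and $F\in C^\infty(M)$ define
\[\nu_p(g)=\max\{c_p(g),c_p(g^{-1})\},\qquad\bar c_p(g)=\lim_{m\to\infty}\frac{c_p(g^m)}{m},\qquad\zeta_p(F)=\bar c_p([F]),\]
and let $\mu_p$ be the restriction of $-vol(M)\bar c_p$ to $\tH\times\{0\}$.

\begin{cor}\label{qm}
The function $\mu_p$ is a stable Calabi quasimorphism with defect at most $2b\,vol(M)$, and $\zeta_p$ extends to a symplectic quasi-state. Moreover $\nu_p$ is a conjugation-invariant pseudonorm on $\G$, and
\begin{equation}\label{lip}
|\bar c_p(g)-\bar c_p(g')|\leq\nu_p(g^{-1}g').
\end{equation}
\end{cor}
\begin{proof}
By Proposition \ref{props}(ii), $0\leq c(g)+c(g')-c(gg')\leq b$, so $\bar c_p$ is a homogeneous quasimorphism of defect at most $2b$. Stability follows from (i). By (v), $\bar c_p([H])=0$ if $H$ has displaceable support; this gives the Calabi and vanishing properties. The other quasi-state axioms follow as in \cite{EP06} from (i), (iv), and the additivity of $\bar c_p$ on commuting elements. Finally, $(g')^m$ is the product of $g^m$ and $m$ conjugates of $g^{-1}g'$, which gives (\ref{lip}).
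\end{proof}

\subsection{Locality}

Let $\T$ be a product of $2n$ circles with a standard symplectic form. Write $c_p^{\T}$ for Schwarz's spectral invariant of its fundamental class over $\F_p$ \cite{Sc}, and $\nu_p^{\T}(g)=\max\{c_p^\T(g),c_p^\T(g^{-1})\}$.

\begin{prop}\label{local}
Let $W'\subset\T$ be the product of a coordinate subtorus and an open box, let $W\Subset W'$, and fix a symplectic embedding $W'\to M$. There is $\hbar>0$ such that every Hamiltonian $H$ supported in $W$ with $\|H\|\leq\hbar$ satisfies $\nu_p([H])\leq\nu_p^{\T}([H])$.
\end{prop}

\begin{proof}
Enlarge $W$ to a set of the same form as $W'$, and choose another such set with $W\Subset W''\Subset W'$. Use almost complex structures on $M$ and $\T$ which agree with $J_0$ on $W''$. Take $a=5\hbar$ smaller than $1$, than $\delta$, and than the area of any holomorphic sphere in $M$. Take it also smaller than the lower bound, given by the monotonicity lemma, for the area of a holomorphic curve crossing the shell $W''\setminus W$. Below energy $a$ there is then neither bubbling nor any contribution from $\eta$. A loop which is contractible in $W'$ has a well-defined \emph{local action}, computed with a capping in $W'$.

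It suffices to show that $c_p(H)\leq s$ whenever $\max\{0,c_p^\T(H)\}<s<2\hbar$. Approximate $H$ in $C^\infty$ by nondegenerate Hamiltonians $H_\ep$ on $M$ and on $\T$ which agree on $W''$, and perturb the almost complex structures likewise to achieve regularity. We claim that for small $\ep$, in either manifold, the following solutions are contained in $W''$:
\begin{itemize}
\item planes contributing to $\Phi^a_{0,H_\ep}$ whose capped asymptotic orbit has action greater than $s$;
\item cylinders starting at an orbit of local action $s'\in(s,a]$ and having energy less than $s'-s$.
\end{itemize}

Suppose otherwise, and let $\ep\to0$. For cylinders, translate the first loop meeting $\partial W''$ to the origin; do the same for planes if that loop escapes to infinity in the domain. The limit is a cylinder for $H$ which meets $\partial W''$. Its earlier loops lie in $\overline{W''}$ and have local action at least $s>0$. Along a subsequence they converge to an orbit of $H$, which must lie in $\overline W$. In the remaining case the limit is a plane for $H$ which is not contained in $W''$. This plane meets $W$, since a holomorphic disc has nonpositive action.

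In both cases the limit crosses the shell, where it is holomorphic. Truncate it along loops close to orbits of $H$. At most one boundary loop is away from $\overline W$, and that loop is nearly constant. So the monotonicity lemma applies, and it contradicts the energy bound $a$. This proves the claim.

On $\T$, the boundary depth of $H_\ep$ is at most $2\|H_\ep\|$ \cite{U11b}. The PSS cycle of the fundamental class is homologous to a cycle of action below $s$, and is therefore homologous to it through a chain of action below $a$. Thus it is a boundary in the complex of the action window $(s,a]$.

By the claim, this window complex is a subcomplex of the reduction modulo $T^{a-s}$ of the complex $C(H_\ep)$ of $M$. The inclusion sends an orbit $\alpha$ of local action $s'$ to $T^{a-s'}\alpha$, and sends the PSS cycle to $u=\Phi^a_{0,H_\ep}[M]$. So $u$ differs by a boundary from $T^{a-s}x$, for a chain $x$ which is a cycle modulo $T^E$. Therefore $w(u)\geq a-s$, and $c_p(H_\ep)=a-w(u)\leq s$.
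\end{proof}

\section{Some topological input}\label{topsect}

\subsection{Generating functions}\label{gfsect}

Let $X$ be a torus. Our generating functions $S\co X\times\R^d\to\R$ are sums of a nondegenerate quadratic form on $\R^d$ and a $C^1$-bounded function. Let $V_-$ be a maximal negative subspace for the form. A \emph{negative cycle} for $S$ is a locally finite cycle which stays within bounded distance of $X\times V_-$ and is homologous to it through a chain with the same property. Viterbo's invariants \cite{V92} over a field $\K$ are
\[c_+^\K(S)=\inf_Y\sup_YS,\qquad c_-^\K(S)=-c_+^\K(-S),\]
where $Y$ runs over the negative cycles with coefficients in $\K$. We use the following facts, valid over any field.

\begin{itemize}
\item[(G1)] A Lagrangian Hamiltonian isotopic to the zero section has a generating function. Its invariants are determined by the Lagrangian up to a common additive constant independent of $\K$ \cite{V92},\cite{Th}.
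\item[(G2)] These invariants agree with the Floer-theoretic ones \cite{MO},\cite{Mi},\cite{V18}. In particular, for a Hamiltonian $H$ on $\T$, the graph of the lifted time-one map is a Lagrangian in $T^*\T$. If $S$ is its generating function, normalized by the action, then $c_p^\T(H)=c_+^{\F_p}(S)$ and $c_p^\T(\bar H)=-c_-^{\F_p}(S)$.
\item[(G3)] The difference $c_+^\K-c_-^\K$ is uniformly bounded on the Lagrangians as in (G1) which lie in a given disc bundle of $T^*X$. This is Shelukhin's solution of the Viterbo conjecture for tori \cite{Sh}.
\end{itemize}

\subsection{A Lagrangian torus which detects a prime}

We first construct a function of four variables having the required behavior and a special separated form.

\begin{lemma}\label{block}
For each prime $p$ there is a smooth function on $T^4$ of the form
\[F(x,z,u,u')=f(x,u)+f'(x,u')-g(x,z)\]
which admits the following cycles:
\begin{itemize}
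\item[(i)] a $\Z[1/p]$-cycle $Y$ in $T^2_{x,z}\times\R^2_{u,u'}$, homologous to $T^2\times\{0\}$, on which $F\leq1/4$;
\item[(ii)] an $\F_p$-cycle $Y'$ in $\R^2_{x,z}\times T^2_{u,u'}$, homologous to $\{0\}\times T^2$, on which $F\geq3/4$.
\end{itemize}
\end{lemma}

\begin{proof}
Divide $\R/\Z$ into the cells $I_i=[i/p,(i+1)/p]$, $i\in\Z/p$, with midpoints $m_i\in(0,1)$. Choose the following smooth periodic functions with values in $[0,1]$:
\begin{itemize}
\item $w_i$, equal to $1$ on $I_i$ and to $0$ at $m_j$ for $j\neq i$;
\item $\rho$, equal to $1$ on $[\frac14,\frac23]$ and to $0$ at $\frac34$;
\item $\rho'$, equal to $1$ on $[\frac13,\frac34]$ and to $0$ at $\frac14$;
\item $\beta_{ij}$ for $i,j\in\Z/p$, with maximum $1$ and with disjoint supports in $(\frac13,\frac23)$.
\end{itemize}
Put
\begin{align*}
f(x,u)&=3\rho(x)\cos^2(\pi pu)+\sum_{i,j}\beta_{ij}(x)w_i(u),\\
f'(x,u')&=3\rho'(x)\cos^2(\pi pu')+\sum_{i,j}\beta_{ij}(x)w_j(u').
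\end{align*}
Let $C$ be the boundary of the square $[\frac14,\frac34]^2$ in the $(x,z)$-torus. On $C$ define $g$ to be $2$ on the vertical sides, $2-\sum_{j\neq i}\beta_{ij}(x)$ on the top, and $2-\sum_{j\neq i+1}\beta_{ij}(x)$ on the bottom.

Then $F\leq0$ along the top at $(u,u')=(m_i,m_i)$, and along the bottom at $(m_{i-1},m_i)$. On the right side $f=0$, so there we can move $u$ from $m_i$ to $m_{i-1}$ within $(0,1)$ while keeping $F\leq0$. On the left side we can move $u'$ in the same way. This gives a loop in $C\times\R^2$ which covers $C$ exactly $p$ times and on which $F\leq0$.

Extend $g$ smoothly to $T^2$. The loop thickens to a $p$-fold cover $\tilde N$ of a thin closed annulus $N$ around $C$, with $F\leq1/4$ on $\tilde N$. Now increase $g$ away from $C$ so that $g\geq\max(f+f')$ outside the interior of $N$. Let $Y$ be the sum of $\frac1p\tilde N$, of $(T^2\setminus N)\times\{0\}$, and of chains in $\partial N\times\R^2$ joining their boundaries. This proves (i).

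For (ii), consider a loop in $\{F<1\}\subset C\times T^2$. Where $x\leq\frac23$ the coordinate $u$ cannot reach an endpoint of a cell, so the index $i$ of its cell is locally constant. Where $x\geq\frac13$ the same holds for the index $j$ of the cell of $u'$. A passage along the top or bottom between $x=\frac13$ and $x=\frac23$ therefore has a well-defined pair $(i,j)$. It meets a point with $\beta_{ij}=1$, at which $F\geq2-g$. Hence $j=i$ for passages along the top, and $j=i+1$ for passages along the bottom. It follows that the loop winds around $C$ a multiple of $p$ times.

So the pullback of the generator of $H^1(C;\F_p)$ vanishes on $\{F<1\}$. By duality in the closed manifold $C\times T^2$, the class of the fiber $T^2$ is represented over $\F_p$ in the complement of $\{F\leq3/4\}$.
\end{proof}

We now string together many weakly coupled copies of $F$, in the spirit of the anti-integrable limit \cite{AA}.

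\begin{proof}[Proof of Theorem \ref{torus}]
Let $D=1+\max|F|$. Choose a smooth $1$-periodic function $h$ with values in $[0,D]$, equal to $0$ on $[-\frac18,\frac18]$ and to $D$ on $[\frac38,\frac58]$. For $\kappa>0$ and $m\geq2$ set
\[S=\sum_{i=1}^m\big(F(x_i,z_i,u_i,u_i')+h(s_i)+h(t_i)-D\big)+\kappa(Q_+-Q_-),\]
where
\begin{align*}
Q_+&=\sum_{i=1}^m\big((u_i-s_i)^2+(u_i'-u_i)^2+(t_i-u_i')^2\big),\\
Q_-&=\sum_{i=1}^m\big((x_i-x_{i-1})^2+(z_i-t_{i-1})^2+(s_i-z_i)^2\big).
\end{align*}
The base variables are $(x_0,t_0)\in T^2$, and the fiber variables are the $6m$ differences in $Q_\pm$.

Read the variables in the order $t_m,u_m',u_m,s_m,z_m,t_{m-1},\ldots$. Because $F$ is separated, $S$ is built from the zero function by two kinds of step. One adds a function of the two base variables. The other turns one base variable into a fiber variable, coupled to its replacement by $\pm\kappa$ times the square of their difference. On Lagrangians these steps are the time-one maps of a function on $T^2$ and of a multiple of the square of one momentum. Thus $S$ generates an embedded torus $L$ Hamiltonian isotopic to the zero section.

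By a \emph{staircase with ramp} $I$ we mean a continuous function $r$ with $r(t+1)=r(t)+1$ and $|r(t)-t|\leq2$ which takes integer values outside $I+\Z$. We regard $Y$ and $Y'$ as periodic cycles in $\R^4$.

\emph{Upper bound.} Take staircases $r,r'$ with disjoint ramps in $(-\frac18,\frac18)$. Consider the cycle on which $x_0,t_0$ and the $s_i$ are arbitrary and
\[(x_i,z_i,u_i-r(s_i),u_i'-r(s_i))\in Y,\qquad t_i=r'(s_i).\]
Replacing each copy of $Y$ by $\R^2\times\{0\}$ gives a homology to a bounded graph over $\{Q_+=0\}$. So this is a negative cycle for $S$ over $\Z[1/p]$. On it $Q_+\leq C_0m$, with $C_0$ independent of $m$ and $\kappa$.

The $i$th summand of $S$ is at most $1/4$ on this cycle. Indeed, if $s_i$ is on neither ramp, then $F\leq1/4$ and $h(t_i)=0$. If it is on the ramp of $r$, then $h(s_i)=h(t_i)=0$. If it is on the ramp of $r'$, then $F\leq1/4$ and $h(s_i)=0$. Hence
\[c_+^\K(S)\leq m(\tfrac14+\kappa C_0)\qquad(\mathrm{char}\,\K\neq p).\]

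\emph{Lower bound.} Take staircases $\tilde r,\tilde r'$ with disjoint ramps in $(\frac38,\frac58)$, and staircases $r_i$ with ramps $(\frac{i-1}m,\frac im)$. Consider the cycle on which $x_0$ and all of the $t_i$ are arbitrary and
\[(x_i-r_i(x_0),z_i-\tilde r(t_{i-1}),u_i,u_i')\in Y',\qquad s_i=\tilde r'(t_{i-1})+\tfrac12.\]
As before, this is a negative cycle for $-S$ over $\F_p$, and on it $Q_-\leq C_0m$ after enlarging $C_0$.

Suppose that $r_i(x_0)\in\Z$. We claim that
\[F(x_i,z_i,u_i,u_i')+h(s_i)+h(t_{i-1})-D\geq\tfrac34.\]
If $t_{i-1}$ is on neither ramp, then $F\geq3/4$ and $h(s_i)=D$. If it is on the ramp of $\tilde r$, then $h(s_i)=h(t_{i-1})=D$. If it is on the ramp of $\tilde r'$, then $F\geq3/4$ and $h(t_{i-1})=D$. This proves the claim.

For given $x_0$, at most one index has $r_i(x_0)\notin\Z$, and for this index the expression is at least $-2D$. Since $h(t_m)-h(t_0)\geq-D$, we obtain
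\[c_-^{\F_p}(S)\geq\tfrac34(m-1)-3D-\kappa C_0m.\]
Now take $\kappa C_0<1/8$ and $m$ large.
\end{proof}

\subsection{Homogenization}

Let $n\geq2$ and $\rho>0$. Let $\T=T^n\times(\R/6\rho\Z)^n$, with coordinates $(q,y)$ and symplectic form $dy\wedge dq$, and put $W_\rho=T^n\times(-\rho,\rho)^n$. For small $\rho$, the set $W_{2\rho}$ embeds in any given symplectic manifold of dimension $2n$.

\begin{prop}\label{model}
Let $\mathcal{P}$ be a finite set of primes, let $p_1\neq p_2$ belong to $\mathcal{P}$, and let $\hbar>0$. There are Hamiltonians $K_j$ $(j\geq1)$ and smooth functions $h_p(y)$ $(p\in\mathcal{P})$, all supported in $W_\rho$ and of norm at most $\hbar$, such that
\[\lim_{j\to\infty}\nu_p^\T([h_p]^{-1}[K_j])=0\quad\text{for all }p\in\mathcal{P},\]
and such that the time-one maps of $h_{p_1}$ and $h_{p_2}$ are different.
\end{prop}

The main step is Viterbo's homogenization theorem \cite{V23}. Since we need it in positive characteristic we include a proof, following his original approach through (G3).

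\begin{proof}
Let $L$ be the product of the torus of Theorem \ref{torus}, for the prime $p_1$, with the zero section of $T^*T^{n-2}$. Choose a compactly supported $H$ whose time-one map $\phi$ sends $L$ to the zero section. After replacing $H$ by $\sigma H(t,q,y/\sigma)$ and rescaling $L$ accordingly, we may assume that $H$ is supported in $W_{\rho/2}$ and that $\|H\|\leq\hbar$.

Write the graph of a Hamiltonian diffeomorphism $\psi$ of $\T$ over the initial position $q$ and the final momentum $y$, with generating function $S(q,y;\xi)$ normalized by the action. For fixed $y$, this function generates the translate by $-y$ of $\psi^{-1}(T^n\times\{y\})$. Denote its invariants over $\F_p$ by $\ell^y_\pm(\psi)$. If $S_i$ generates $\psi_i$, then $\psi_N\cdots\psi_1$ is generated by
\begin{equation}\label{comp}
\sum_{i=1}^NS_i(q_i,y_i;\xi_i)+\sum_{i=1}^{N-1}\langle y_i-y,q_i-q_{i+1}\rangle,
\end{equation}
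with base variables $(q_1,y)$ and $y_N=y$.

Fix $y$. A product of negative cycles for the $S_i(\cdot,y;\cdot)$, lifted periodically in the $q_i$ and placed at $y_i=y-\ep(q_i-q_{i+1})$, is a negative cycle for (\ref{comp}). As $\ep\to0$ the second sum and the displacement of the $y_i$ together contribute at most $O(\ep)$. So $\ell_+^y$ is subadditive, and dually $\ell_-^y$ is superadditive.

By (G3), $\ell_+^y(\phi^m)-\ell_-^y(\phi^m)$ is bounded independently of $m$ and $y$. Hence $\ell^y_\pm(\phi^m)/m$ converge uniformly to a continuous function $\overline H_p(y)$. It is supported in $[-\rho/2,\rho/2]^n$, is bounded by $\|H\|$, and lies between $\ell_-^y(\phi)$ and $\ell_+^y(\phi)$. By Theorem \ref{torus},
\begin{equation}\label{differ}
\overline H_{p_2}(0)<\overline H_{p_1}(0).
\end{equation}

Let $h(y)$ be smooth with $\max|h-\overline H_p|<\ep$. We claim that
\begin{equation}\label{growth}
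\nu_p^\T([h]^{-j}[H]^j)\leq j\ep+O(1)\qquad(j\to\infty).
\end{equation}
Choose $m$ with $\ell_+^y(\phi^m)<m(h(y)+\ep)$ for all $y$, and let $S$ generate $\phi^m$. It is enough to treat $j=mN$. Triangulate the $y$-torus finely. Then each vertex has a negative cycle in $T^n\times\R^d$ on which $S(\cdot,y;\cdot)\leq m(h(y)+\ep)$ for all $y$ in the adjacent simplices. We can take these cycles to be standard outside a compact set. They are mutually homologous, and there is no homology in higher degrees. So the assignment extends to a chain map $\sigma$ on the simplicial chains of the $y$-torus, which takes simplices of positive dimension to compact chains.

Apply the iterated Alexander--Whitney diagonal to the fundamental cycle of the $y$-torus, obtaining $\sum\pm e_0\otimes\cdots\otimes e_N$. In each term the $e_i$ are faces of one simplex, and at most $n$ of them have positive dimension. The cycle
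\[\sum\pm e_0\times\sigma(e_1)\times\cdots\times\sigma(e_N),\]
with $y\in e_0$, gives as above a negative cycle for (\ref{comp}) over the whole of $\T$. On it all but $n$ of the summands are at most $m(h(y)+\ep)$, and the others are bounded above independently of $N$. The class $[h]^{-j}[H]^j$ is generated by (\ref{comp}) minus $jh(y)$, so its invariant $c_+$ is at most $j\ep+O(1)$. The same argument for $-S$ bounds $-c_-$. By (G2), this proves (\ref{growth}).

For $s\geq0$ let $H_{j,s}$ be the Hamiltonian which runs $H(jt,jq,y)$ for time $\lfloor sj\rfloor/j$. Thus $\|H_{j,s}\|\leq s\|H\|$. If $\Sigma$ generates $[jsh]^{-1}[H]^{\lfloor sj\rfloor}$, then $\frac1j\Sigma(jq,y;\xi)$ generates $[sh]^{-1}[H_{j,s}]$. The full preimage of a negative cycle under a finite covering of the base is a negative cycle, over any field. So (\ref{growth}) gives
\[\limsup_{j\to\infty}\nu_p^\T([sh]^{-1}[H_{j,s}])\leq s\max|h-\overline H_p|.\]

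It remains to make the limits smooth. Let $h_p=\overline H_p\ast\varrho$, where $\varrho\geq0$ is a bump function of integral one. Choose its support so small that $h_p$ is supported in $(-\rho,\rho)^n$ and that, by (\ref{differ}), $h_{p_1}\neq h_{p_2}$. Approximate these convolutions uniformly by Riemann sums $\sum_is_i\overline H_p(\cdot-y_i)$ with $s_i\geq0$ and $\sum s_i=1$. The corresponding concatenations of translates of the $H_{j,s_i}$ have norm at most $\hbar$, and a diagonal sequence of them is the required $K_j$.

Finally, the gradient of $h_{p_1}-h_{p_2}$ is continuous, compactly supported, and not identically zero. It therefore takes a value outside $\Z^n$, and so the two time-one maps differ.
\end{proof}

\section{Calabi quasimorphisms}\label{qmsect}

We use the following form of a standard lemma of Goursat type.

\begin{lemma}\label{group}
Let $\D$ be a group whose commutator subgroup $\D'$ is perfect and is contained in every noncentral normal subgroup. Let $\mathcal{L}\leq\D^r$ contain the diagonal. Suppose that for all $i\neq j$ there is $\theta\in\mathcal{L}$ with $\theta_i\theta_j^{-1}$ noncentral. Then $(\D')^r\subset[\mathcal{L},\mathcal{L}]$.
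\end{lemma}
\begin{proof}
For $I\subset\{2,\ldots,r\}$ let $N_I$ be the set of first components of those elements of $\mathcal{L}$ whose components in $I$ are trivial. This is a normal subgroup of $\D$. By hypothesis each $N_{\{j\}}$ is noncentral, so it contains $\D'$. Since $[N_I,N_J]\subset N_{I\cup J}$ and $\D'$ is perfect, induction gives $\D'\subset N_{\{2,\ldots,r\}}$. By symmetry $(\D')^r\subset\mathcal{L}$, and $(\D')^r$ is perfect.
\end{proof}

Banyaga \cite{Ban} proved that $Ham(M,\omega)$ is simple and $\tH$ is perfect. So the lemma applies to $\D=\G$, with $\D'=\tH$. He also proved that, for an open cube $B$, the kernel of the Calabi homomorphism on $Ham_c(B)$ is simple and equals the commutator subgroup. So the lemma applies to $\D=Ham_c(B)$ as well.

\begin{proof}[Proof of Theorems \ref{weak} and \ref{main}(i)]
Give the $i$th factor of $\G^r$ the topology of $\nu_{p_i}$, and let $\mathcal{L}$ be the closure of the diagonal. It is a subgroup, since the pseudonorms are conjugation-invariant.

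Embed $W_{2\rho}$ in $M$ for some small $\rho$. Apply Proposition \ref{model} to $\mathcal{P}=\{p_1,\ldots,p_r\}$ and any two of its members, with $\hbar$ equal to half the constant of Proposition \ref{local}. By that proposition the convergence $[K_j]\to[h_p]$ also holds in $M$, with respect to $\nu_p$. Thus $([h_{p_1}],\ldots,[h_{p_r}])\in\mathcal{L}$, and the two chosen components have different time-one maps.

By Lemma \ref{group}, every element of $\tH^r$ is a product of commutators of elements of $\mathcal{L}$. It is therefore a limit of products of commutators of diagonal elements, and these lie in the diagonal of $\tH^r$. This proves Theorem \ref{weak}.

Each $\mu_p$ is surjective by the Calabi property. So (\ref{lip}) gives Theorem \ref{main}(i).
\end{proof}

\section{Quasi-states}\label{qssect}

Let $n\geq3$. Suppose for contradiction that
\begin{equation}\label{relation}
a_1\zeta_{p_1}+\cdots+a_r\zeta_{p_r}=0,\qquad a_1\neq0,
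\end{equation}
with the $p_i$ distinct, and write $\zeta=\zeta_{p_1}$. We will show that $\zeta$ cannot detect the motion of a level set of a Morse function, either through regular values or through critical ones.

We need an estimate of the type used in \cite{EPZ}. The class $[tF]^{-1}[t(F+G)]$ is generated by the functions $G\circ\phi_F^s$, $0\leq s\leq t$. If they are all supported in $U$, then (\ref{lip}) and Proposition \ref{props}(v) give
\begin{equation}\label{thin}
|\zeta(F+G)-\zeta(F)|\leq\mathcal{E}(U)/t.
\end{equation}

\subsection{Flow boxes}

A \emph{box} is a symplectic embedding $B\times R\to M$ which extends to a neighborhood of the closure. Here $B\subset\R^{2n-2}$ is an open cube with coordinate $x$, and $R$ is an open rectangle with canonical coordinates $(\tau,P)$. The group $\D=Ham_c(B)$ acts on the box through its first factor.

\begin{lemma}\label{move}
Suppose that $F\in C^\infty(M)$ is independent of $x$ on a box, and that $G$ is compactly supported in the box. Then $\zeta(F+G\circ\theta^{-1})=\zeta(F+G)$ for all $\theta\in\D'$.
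\end{lemma}

\begin{proof}
Let $\mathcal{K}\leq\G$ consist of the classes of Hamiltonians compactly supported in the box. Then $\D$ acts on $\mathcal{K}$ by $\theta\cdot[H]=[H\circ\theta^{-1}]$. The action preserves each $\nu_p$, because $\theta\times id$ extends to a Hamiltonian diffeomorphism of $M$. Pointwise convergence on $\mathcal{K}$ with respect to $\nu_p$ thus defines a group topology on $\D$. Let $\mathcal{L}$ be the closure of the diagonal in $\D^r$, where the $i$th factor has the topology associated to $p_i$.

Apply Proposition \ref{model} in dimension $2n-2\geq4$, with $W_{2\rho}$ embedded in $B$ and with $\hbar$ small. We claim that $\phi_{K_j}\to\phi_{h_p}$ in the topology associated to $p$. Let $\chi_j^t$ be the isotopy of $B$ generated by $\bar h_pK_j$. We must show that $\nu_p((\chi_j^1\cdot\Theta)\Theta^{-1})\to0$ for each $\Theta\in\mathcal{K}$.

By fragmentation \cite{Ban}, we may assume that $\Theta$ is supported either in $(B\setminus\overline{W_\rho})\times R$ or in $W_{3\rho/2}\times R$. In the first case there is nothing to prove. In the second, the path of commutators of $\chi_j^t\times id$ with $\Theta$ is generated by a Hamiltonian supported in $W_{3\rho/2}\times R$, of norm at most $4\hbar$. Regard this set as lying in the product of $\T$ with a large two-torus. There the commutator has pseudonorm at most twice that of $\chi_j\times id$. The latter equals $\nu_p^\T([h_p]^{-1}[K_j])$, since the two maps have the same generating function. Proposition \ref{local} now proves the claim.

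By Lemma \ref{group}, $(\theta,1,\ldots,1)\in\mathcal{L}$. For small $t>0$ the class $\Theta=[tF]^{-1}[t(F+G)]$ belongs to $\mathcal{K}$. Since $F$ is independent of $x$,
\[\psi\cdot\Theta=[tF]^{-1}[t(F+G\circ\psi^{-1})]\qquad(\psi\in\D).\]
So by (\ref{lip}) we can choose $\psi\in\D$ for which $\zeta_{p_i}(F+G\circ\psi^{-1})$ is arbitrarily close to $\zeta(F+G\circ\theta^{-1})$ for $i=1$, and to $\zeta_{p_i}(F+G)$ for $i>1$. Evaluate (\ref{relation}) at $F+G\circ\psi^{-1}$ and at $F+G$, and subtract.
\end{proof}

An \emph{$\ep$-step} is a smooth nondecreasing function $\chi\co\R\to[0,1]$ which equals $0$ on $(-\infty,-\ep]$ and $1$ on $[\ep,\infty)$. Consider a box with $R=I\times(-10\ep,10\ep)$ on which $F=P$. For an $\ep$-step $\chi$ and $G\in C_c^\infty(B\times I)$ with $|G|\leq\ep$, let $F_G$ be the smooth function equal to $\chi(P+G)$ in the box and to $\chi(F)$ elsewhere.

\begin{lemma}\label{plug}
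If $|G|\leq\ep/5$, then $\zeta(F_G)=\zeta(F_0)$.
\end{lemma}

\begin{proof}
Let $q_1$ be a position coordinate on $B$, and let $\sigma>0$ be small. The three unions of strips
\[\Pi_i=\{q_1/\sigma\in\tfrac i3+(-\tfrac15,\tfrac15)+\Z\},\qquad i=0,1,2,\]
cover $B$. Let $\varpi_i$ be a subordinate partition of unity. Choose smooth $1$-periodic functions $\alpha_i$ with values in $[0,4]$, with mean one and with disjoint supports. Put
\[G^\sharp(x,\tau)=G(x,\tau)\sum_i\alpha_i(N\tau)\varpi_i(x).\]

We first show that $\zeta(F_{G^\sharp})\to\zeta(F_G)$ as $N\to\infty$ with $\sigma$ fixed. Let $A_i$ be a periodic primitive of $\alpha_i-1$, and set $S=\frac1NG\sum_iA_i(N\tau)\varpi_i$. The time-one map of $S$, or of $-S$, fixes $\tau$, moves $x$ by $O(1/N)$, and adds $G^\sharp-G+O(1/N)$ to $P$. Cut off this Hamiltonian in $P$ outside $|P|\leq5\ep$, and let $\psi$ be the resulting diffeomorphism of $M$. On $|P|\leq3\ep$ we have $F_G\circ\psi=F_{G^\sharp}+O(1/N)$. Above this slab both functions equal $1$, and below it both equal $0$. The assertion follows from the invariance and continuity of $\zeta$.

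Now $G^\sharp$ is a finite sum of functions which have disjoint supports in $\tau$, each of them supported in one $\Pi_i$. Apply Lemma \ref{move} to each in turn, using a box over its $\tau$-interval and an element of $\D'$ which translates its support by $-i\sigma/3$ in the $q_1$ direction. We obtain a function $G^\flat$, supported in $\Pi_0\times I$, with $\zeta(F_{G^\flat})=\zeta(F_{G^\sharp})$.

The support of $F_{G^\flat}-F_0$ lies in a compact subset of the box which is independent of $\sigma$ and $N$. The flow of $F_0$ preserves $x$. So (\ref{thin}) applies, with a time $t$ independent of $\sigma$ and $N$, and with $U$ the part of $\Pi_0\times R$ in a fixed compact subset of the box. Translation by $\sigma/2$ in $q_1$ displaces $U$, so $\mathcal{E}(U)=O(\sigma)$. Let $N\to\infty$ and then $\sigma\to0$.
\end{proof}

\subsection{Level sets}

\begin{lemma}\label{regular}
Let $s$ be a regular value of $F\in C^\infty(M)$. The number $Z(F,s)=\zeta(\chi(F-s))$ is the same for all $\ep$-steps $\chi$ with $\ep$ sufficiently small. It is locally constant on the space of such pairs $(F,s)$.
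\end{lemma}

\begin{proof}
Assume $s=0$. Cover $F^{-1}(0)$ by finitely many open sets $U_j$, each relatively compact in a box on which $F=P$. Choose $G_j\geq0$ supported in $U_j$, with $\sum G_j\leq1$ everywhere and $\sum G_j=1$ near $F^{-1}(0)$. Put $F_j=F+\ep\sum_{i<j}G_i$.

By the flow box theorem with parameters, for small $\ep$ the set $U_j$ still lies in a fixed compact part of a box, of size independent of $\ep$, on which $F_j=P$. There $\ep G_j$ is bounded above by a compactly supported function $G(x,\tau)$ with $0\leq G\leq\ep$. For any $\ep$-step $\chi$ we have
\[\chi(F_j)\leq\chi(F_{j+1})\leq(F_j)_G.\]
By Lemma \ref{plug} and monotonicity, $\zeta$ takes the same value on these three functions. For small $\ep$ we also have $\chi(F+\ep\sum G_j)=\chi(F+\ep)$. Repeating the argument with the opposite sign gives
\[\zeta(\chi(F-\ep))=\zeta(\chi(F))=\zeta(\chi(F+\ep)).\]

If $\chi,\chi'$ are $\ep/3$-steps and $|F'-F|\leq\ep/3$, then $\chi(F-\ep)\leq\chi'(F')\leq\chi(F+\ep)$. So $\zeta(\chi'(F'))=\zeta(\chi(F))$, which proves both assertions.
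\end{proof}

It follows that $Z(F,s)$ is unchanged when $F$ is composed with a diffeomorphism isotopic to the identity. Monotonicity also shows that $Z(F,s)=\zeta(\chi(F-s))$ for \emph{every} $\ep$-step, provided that $[s-\ep,s+\ep]$ consists of regular values.

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $F$ be a Morse function with distinct critical values. We have $Z(F,s)=1$ for $s<\min F$ and $Z(F,s)=0$ for $s>\max F$. By Lemma \ref{regular}, we will have a contradiction once we show that $Z(F,s)$ does not change as $s$ crosses a critical value, say $0$.

Two of the squares in the Morse normal form have the same sign. So near the critical point there are oriented coordinates $(u,z)\in\R^{2n-2}\times\C$ in which $F=Q(u)\pm|z|^2$, with $Q$ a quadratic form. Let $\beta$ be a radial bump function in a small ball of this chart, equal to $1$ near the origin. For small $\ep>0$ put $F'=F+3\ep\beta$. Along the path
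\[(F+3t\ep\beta,\;-\ep+2t\ep),\qquad0\leq t\leq1,\]
the second entry is a regular value of the first. Hence $Z(F',\ep)=Z(F,-\ep)$, and it remains to show that $Z(F',\ep)=Z(F,\ep)$.

Fix an $\ep/2$-step $\chi$. The two numbers in question are the values of $\zeta$ on $\chi(F'-\ep)$ and $\chi(F-\ep)$. By the disc theorem, for each $\sigma\in(0,1]$ there is a diffeomorphism isotopic to the identity which carries our Morse chart into a fixed Darboux chart by $(u,z)\mapsto(u,\sigma z)$. Push $F$ and $F'$ forward by it; this does not change the two numbers.

The flow of $\chi(F-\ep)$ in the image of the Morse chart now preserves $|z|$, and moves $u$ at a speed bounded independently of $\sigma$. So, for a time $t$ independent of $\sigma$, it keeps the support of $\chi(F'-\ep)-\chi(F-\ep)$ within that image. The image is an ellipsoid of width $O(\sigma)$ in the $z$ direction, so its displacement energy tends to zero with $\sigma$. By (\ref{thin}), $Z(F',\ep)=Z(F,\ep)$. This contradiction shows that no relation (\ref{relation}) exists.
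\end{proof}

\end{document}
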